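\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Corollary}[theorem]{Corollary}

\newcommand{\LL}{\mathscr{L}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bZ}{\mathbf{Z}}

\title{Sums of arbitrary linear transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the growth of the smallest possible size of $\LL_1(A)+\dots+\LL_k(A)$, over sets $A$ of $N$ points, for every tuple of real or complex matrices $\LL_1,\dots,\LL_k$ of a common size. The matrices may be singular, rectangular and non-commuting. We attach to them a rational number $\alpha$ and an integer $r\geq 0$, and show that the minimum has order $N^{\alpha}$ when $r=0$, and equals
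\[ N^{\alpha}\exp\big(\Theta((\log N)^{r/(r+1)})\big) \]
when $r\geq 1$. Our second result is an inverse theorem. For a stable tuple in dimension at least two, any set whose sumset has size at most $K|A|^{\alpha}$ has a subset of density $K^{-O(1)}$ with doubling $K^{O(1)}$. These bounds do not depend on the entries of the matrices.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ and $W$ be finite-dimensional complex vector spaces, with $d=\dim V\geq 1$. By a \emph{system} we mean a tuple $\LL=(\LL_1,\dots,\LL_k)$ of linear maps from $V$ to $W$. Given $A\subseteq V$ and $N\in\mathbb{N}$, we write
\[ \LL(A)=\{\LL_1(a_1)+\dots+\LL_k(a_k)\ |\ a_1,\dots,a_k\in A\}
\quad\text{and}\quad \mu(N)=\min_{|A|=N}|\LL(A)|. \]
We describe $\mu(N)$ by means of two invariants. The first is
\[ \alpha=\min_{U\neq 0}\frac{\dim\LL(U)}{\dim U}, \]
where $U$ ranges over subspaces of $V$. A non-zero subspace attaining this minimum is called \emph{critical}. We say that $U$ is \emph{defined over} a field $F\subseteq\CC$ if there are bases of $U$ and $\LL(U)$ in which all the maps $\LL_i:U\to\LL(U)$ have entries in $F$. The second invariant, $r$, is the least transcendence degree over $\QQ$ of a field over which some critical subspace is defined.

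\begin{theorem}\label{main}
Let $\LL$ be any system. Then $\mu(N)\geq N^{\alpha}$ for all $N$. Moreover, there are constants $c,C>0$, depending only on $\LL$, with the following properties. If $r=0$, then $\mu(N)\leq CN^{\alpha}$. If $r\geq1$, then for all large $N$,
\[ N^{\alpha}\exp\big(c(\log N)^{r/(r+1)}\big)\leq\mu(N)\leq N^{\alpha}\exp\big(C(\log N)^{r/(r+1)}\big). \]
\end{theorem}

For real matrices, the minimum over subsets of $\RR^d$ is also $\mu(N)$. Indeed, the map $x+iy\mapsto x+\tau y$ commutes with real matrices, and it is injective on a given finite set for all but finitely many $\tau\in\RR$.

The simplest case is $A+\lambda\cdot A$ with $\lambda$ transcendental. Here $\alpha=r=1$, and we recover the lower bound of Conlon and Lim \cite{CLt} and the construction of Konyagin and \L aba \cite{KL}. More generally, if $V=W$ and $\LL_1$ is the identity, then $\alpha=1$ and the critical subspaces are the non-zero common invariant subspaces. Theorem \ref{main} then shows that $\mu(N)$ grows linearly precisely when the matrices, restricted to one of these subspaces, are simultaneously conjugate to algebraic matrices. It also gives the rate of growth in all other cases.

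The main difficulty lies with maps that are not invertible. The usual first step in this subject is to deduce from Ruzsa's inequalities that $A$ has small doubling, as in \cite[Lemma 3.1]{Mu}. For general systems this deduction is false, as we will see shortly. Our second result provides a substitute. We call $\LL$ \emph{stable} if $V$ is its only critical subspace.

\begin{theorem}\label{inv}
Let $\LL$ be a stable system with $d\geq2$, let $K\geq2$, and let $A\subseteq V$ be a finite non-empty set with $|\LL(A)|\leq K|A|^{\alpha}$. Then there is $A'\subseteq A$ with
\[ |A'|\geq K^{-C}|A|\quad\text{and}\quad |A'+A'|\leq K^{C}|A'|, \]
where $C$ depends only on $k$ and $d$.
\end{theorem}

For instance, the three maps $x\mapsto e_i\times x$ on $\CC^3$ form a stable system with $\alpha=1$, although every linear combination of them is singular. Further examples arise when the images of the $\LL_i$ are linearly independent, so that $|\LL(A)|$ is a product of sizes of projections of $A$. We record one such case. For $v\in\RR^d\setminus\{0\}$, let $\nu_v(A)$ be the number of lines parallel to $v$ that meet $A$.

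\begin{Corollary}\label{lines}
Let $k>d\geq2$, and let $v_1,\dots,v_k\in\RR^d$ be such that any $d$ of them are linearly independent. Normalise them so that $v_1,\dots,v_d$ is the standard basis, $v_{d+1}=(1,\dots,1)$, and the remaining vectors have first coordinate $1$. Let $r$ be the transcendence degree of the field generated by all the coordinates, and put $\nu(A)=\prod_i\nu_{v_i}(A)^{1/k}$. If $r\geq1$, then
\[ \min_{|A|=N}\nu(A)=N^{1-1/d}\exp\big(\Theta((\log N)^{r/(r+1)})\big). \]
For every $r$, a set with $\nu(A)\leq K|A|^{1-1/d}$, where $K\geq 2$, satisfies the conclusion of Theorem \ref{inv}.
\end{Corollary}

When $k=d$, every Cartesian product has $\nu(A)=|A|^{1-1/d}$, so stability cannot be omitted from Theorem \ref{inv}. It is also necessary to pass to a subset. For $d=2$ and $k=3$, adding $M$ generic points to an $M\times M$ grid gives a set with $\nu(A)=O(M)$ and $|A+A|\geq M^3$.

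The lower bound for $r\geq1$ in Theorem \ref{main} comes from a structure theorem that holds for all systems. By a \emph{rational subspace} of $V$ we mean a $\QQ$-linear subspace of finite dimension over $\QQ$.

\begin{theorem}\label{str}
Let $\LL$ be any system, let $K\geq2$, and let $A\subseteq V$ be a finite set with $|A|\geq2$ and $|\LL(A)|\leq K|A|^{\alpha}$. Then some critical subspace contains a non-zero rational subspace $G$ such that
\[ \dim_{\QQ}G\leq C\log K\quad\text{and}\quad
\dim_{\QQ}\LL(G)\leq\Big(\alpha+\frac{C\log K}{\log|A|}\Big)\dim_{\QQ}G, \]
where $C$ depends only on $k$ and $d$.
\end{theorem}

Earlier work on these sums has mostly concerned the value of $\mu(N)/N$ when $\alpha=1$ and $r=0$. Bukh \cite{Bu} found its limit for integer dilates, and conjectured a Brunn--Minkowski type bound for integer matrices. Mudgal \cite{Mu} proved the sharp bound $(4-o(1))|A|$ for the sum of a planar set and its image under a map with no real eigenvalue. A corrected form of Bukh's conjecture was proved by Conlon and Lim \cite{CLl} for $k=2$ and, after work of Lopez Bruch, Jing and Mudgal \cite{LJM}, by Yan \cite{Ya} for all $k$. Algebraic dilates were settled by Krachun and Petrov \cite{KP} and Conlon and Lim \cite{CLa}. For a transcendental dilate, the bounds of \cite{KL}, \cite{Sc} and \cite{Sa} preceded the sharp result in \cite{CLt}.

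The inequality $\mu(N)\geq N^{\alpha}$ is the easy part of Theorem \ref{main}, and it has close relatives. For products of rational projections it is the discrete Brascamp--Lieb inequality of Christ, Demmel, Knight, Scanlon and Yelick \cite{CDKSY}. In finite abelian groups, Yan \cite[Lemma 2.1]{Ya} proved its analogue with exponent $1$, and Lau and Nair \cite{LN} proved a related entropy inequality.

We emphasise that we do not find the best constants in Theorem \ref{main}. In particular, we leave open whether $\mu(N)/N^{\alpha}$ converges for every system with $r=0$.

The paper is organised as follows. In \S2 we collect the results that we quote. In \S3 we prove an inverse theorem for entropy, Proposition \ref{ent}, and deduce Theorem \ref{str}. The idea is that the subspaces on which an entropy inequality is nearly tight generate a lattice. Either this lattice contains a smaller critical subspace, or it is complemented, and in the latter case it exhibits a sum of two nearly independent variables with small entropy. In \S4 we combine Theorem \ref{str} with an isoperimetric inequality for matrix algebras to prove Theorem \ref{main}. We finish in \S5 with Theorem \ref{inv} and Corollary \ref{lines}.

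\section{Preliminaries}

All our random variables take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information. If $X$ takes values in a vector space and $U$ is a subspace, then $X/U$ denotes $X$ modulo $U$.

For random variables $X,X'$ in an abelian group, the entropic Ruzsa distance is
\[ \rho(X,X')=H(X-X')-\tfrac12H(X)-\tfrac12H(X'), \]
computed with independent copies. It is symmetric, obeys the triangle inequality, does not increase under homomorphisms, and satisfies $|H(X)-H(X')|\leq2\rho(X,X')$; see \cite{Ta} and \cite{GMT}. Writing $X_z$ for $X$ conditioned on $Z=z$, we put
\[ \sigma(X)=\rho(X,X)\quad\text{and}\quad\sigma(X|Z)=\sum_z\mathbb{P}(Z=z)\sigma(X_z). \]
Clearly $0\leq\sigma(X|Z)\leq H(X|Z)$. We also have
\begin{equation}\label{cond}
\sigma(X|Z,S)\leq2\sigma(X|Z)+I(X;S|Z).
\end{equation}
To check this, we may take $Z$ constant. Then $\sigma(X_s)\leq2\rho(X_s,X)$, and the average of $\rho(X_s,X)$ is at most $\sigma(X)+I(X;S)/2$, since conditioning does not increase entropy.

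The entropic Balog--Szemer\'edi--Gowers theorem is due to Tao \cite{Ta}. The following form results from \cite[Lemma A.2]{GGMT} and the triangle inequality.

\begin{lemma}\label{bsg}
Let $P,R$ be random variables in an abelian group, not necessarily independent, and let $Q=P+R$. Then
\[ \sigma(P|Q)\leq6I(P;R)+4H(Q)-2H(P)-2H(R). \]
\end{lemma}

We pass from random variables to sets using a result of Green, Manners and Tao \cite[Proposition 1.2]{GMT}, combined with Ruzsa's inequality $|B+B|\leq|B-B|^3/|B|^2$.

\begin{lemma}\label{toset}
For every random variable $X$ in an abelian group there is a finite non-empty set $B$, with uniform random variable $X_B$, such that
\[ \rho(X,X_B)\leq6\sigma(X)+\log2\quad\text{and}\quad|B+B|\leq64e^{36\sigma(X)}|B|. \]
\end{lemma}

We also need the weak polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite[Theorem 1.3]{GGMT}.

\begin{lemma}\label{pfr}
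Let $K\geq 2$, and let $B\subseteq\mathbb{Z}^D$ be a finite non-empty set with $|B+B|\leq K|B|$. Then some $B'\subseteq B$ with $|B'|\geq K^{-O(1)}|B|$ has affine dimension $O(\log K)$. The implied constants are absolute.
\end{lemma}

\begin{lemma}\label{epfr}
If $X$ takes values in a vector space over $\QQ$, then there is a rational subspace $\Gamma$ with $\dim_{\QQ}\Gamma+H(X/\Gamma)\ll1+\sigma(X)$.
\end{lemma}

\begin{proof}
Take $B$ from Lemma \ref{toset}. It generates a copy of some $\mathbb{Z}^D$, so we may take $B'$ from Lemma \ref{pfr}. Let $\Gamma$ be the span of $B'-B'$. Then $\dim_{\QQ}\Gamma\ll 1+\sigma(X)$, and $B$ meets at most $|B+B'|/|B'|\leq e^{O(1+\sigma(X))}$ cosets of $\Gamma$. It remains to note that $H(X/\Gamma)\leq H(X_B/\Gamma)+2\rho(X,X_B)$.
\end{proof}

Finally, two algebraic results will be used in \S4. The first combines King's criterion for semistability \cite{Ki} with the description of semi-invariants of quivers as determinants \cite{DW}, \cite{DZ}. These give complex matrices $B_i$, which can be made rational by density.

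\begin{lemma}\label{king}
Suppose that $V$ is critical and $W=\LL(V)\neq0$. Then there are positive integers $a,b$ with $a=\alpha b$, and rational $b\times a$ matrices $B_1,\dots,B_k$, such that $\sum_iB_i\otimes\LL_i:V^a\to W^b$ is invertible.
\end{lemma}

The second is Posner's theorem \cite[Theorem 13.6.5]{MR}. Recall that a ring is \emph{prime} if the product of two non-zero ideals is never zero, and that every subring of a complex matrix algebra satisfies a polynomial identity.

\begin{lemma}\label{posner}
Let $\mathcal{R}$ be a prime ring satisfying a polynomial identity, with centre $\mathcal{Z}$. If $F$ is the field of fractions of $\mathcal{Z}$, then $\mathcal{R}\otimes_{\mathcal{Z}}F$ has finite dimension over $F$.
\end{lemma}

\section{The structure theorem}

Implied constants in this section depend only on $k$ and $d$. We first model a random variable by a family of subspaces. This is the Harder--Narasimhan construction for submodular functions (see, for example, \cite[\S1.3]{BS}), applied to entropy.

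\begin{lemma}\label{hn}
Consider finite-dimensional vector spaces over a fixed field. To each pair $(X,Z)$, with $X$ taking values in such a space, one can attach subspaces $U_t$ $(t>0)$, piecewise constant in $t$ and of non-increasing dimension, so that the following hold.
\begin{enumerate}
\item We have $H(X|Z)=\int_0^\infty\dim U_t\,dt$ and $H(X|Z,X/U_t)\geq t\dim U_t$.
\item Let $(X_1,Z_1),\dots,(X_k,Z_k)$ be independent pairs, with attached subspaces $U_{i,t}$. Put $\bX=(X_1,\dots,X_k)$ and $\bZ=(Z_1,\dots,Z_k)$. For every linear map $\pi$,
\[ H(\pi(\bX)|\bZ)\geq\int_0^\infty\dim\pi(U_{1,t}\oplus\dots\oplus U_{k,t})\,dt. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h(U)=H(X|Z,X/U)=H(X|Z)-H(X/U|Z)$ and $f_t(U)=h(U)-t\dim U$. Submodularity of entropy gives
\begin{equation}\label{super}
f_t(U+U')+f_t(U\cap U')\geq f_t(U)+f_t(U').
\end{equation}
Thus the maximisers of $f_t$ are closed under sums and intersections. Let $U_t$ be the smallest one. The function $\varphi(t)=\max_Uf_t(U)$ is convex and piecewise linear. It equals $H(X|Z)$ at $t=0$ and vanishes for large $t$. Inside an interval of linearity, every maximiser has dimension $-\varphi'(t)$, so the maximiser is unique and does not depend on $t$. This and $f_t(U_t)\geq f_t(0)=0$ prove (1).

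Next we prove (2) for one pair. Let $\Lambda=\ker\pi$, and let $U'_t$ be the smallest maximiser of $f_t$ among subspaces of $\Lambda$. As above, $h(\Lambda)=\int_0^\infty\dim U'_t\,dt$. By \eqref{super}, $f_t(U_t\cap U'_t)\geq f_t(U'_t)$, so $U'_t\subseteq U_t\cap\Lambda$. Hence
\[ H(\pi(X)|Z)=H(X|Z)-h(\Lambda)\geq\int_0^\infty\big(\dim U_t-\dim(U_t\cap\Lambda)\big)\,dt, \]
as required.

It now suffices to show that $U_{1,t}\oplus\dots\oplus U_{k,t}$ is a maximiser for $(\bX,\bZ)$. By induction we may take $k=2$. Given a subspace $\Lambda$ of the direct sum, let $\Lambda_1$ be its intersection with the first summand and $\Lambda_2$ its projection to the second. Then $\dim\Lambda=\dim\Lambda_1+\dim\Lambda_2$, and
\begin{align*}
H(\bX|\bZ,\bX/\Lambda)&=H(X_2|\bZ,\bX/\Lambda)+H(X_1|\bZ,X_2,\bX/\Lambda)\\
&\leq H(X_2|Z_2,X_2/\Lambda_2)+H(X_1|Z_1,X_1/\Lambda_1).
\end{align*}
By independence, equality holds when $\Lambda=\Lambda_1\oplus\Lambda_2$. The claim follows.
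\end{proof}

Now let $X$ take values in $V$, let $(X_i,Z_i)$ be independent copies of $(X,Z)$, and write
\[ Y=\LL_1(X_1)+\dots+\LL_k(X_k),\qquad\Delta(X|Z)=H(Y|\bZ)-\alpha H(X|Z). \]
Lemma \ref{hn}, applied over $\CC$, gives
\begin{equation}\label{def}
\Delta(X|Z)\geq\int_0^\infty\big(\dim\LL(U_t)-\alpha\dim U_t\big)\,dt\geq0.
\end{equation}
Taking $X$ uniform on $A$ and $Z$ constant, we obtain
\begin{equation}\label{power}
|\LL(A)|\geq|A|^{\alpha}.
\end{equation}

To study near equality in \eqref{def}, we need some linear algebra. We call a line $\CC v\subseteq V$ \emph{free} if the non-zero terms of the list $\LL_1(v),\dots,\LL_k(v)$ are linearly independent. Every subset of a free critical line attains equality in \eqref{power}. If $\alpha=0$, then such a line exists.

Put $\mathcal{P}_0=\{0,V\}$ and $\mathcal{Q}_0=\{0,W\}$. Let $\mathcal{P}_{n+1}$ consist of the subspaces $U+U'$, $U\cap U'$ and $\LL_i^{-1}(T)$, and let $\mathcal{Q}_{n+1}$ consist of the subspaces $T+T'$, $T\cap T'$ and $\LL_i(U)$, where $U,U'\in\mathcal{P}_n$, $T,T'\in\mathcal{Q}_n$ and $1\leq i\leq k$.

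\begin{lemma}\label{lat}
There is $n=n(k,d)$ with the following property. Suppose that $V$ is critical, that $W=\LL(V)$, and that there is no free critical line. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\mathcal{P}_n$ contains a critical subspace other than $V$.
\item[(b)] We have $V=V^1\oplus\dots\oplus V^\ell$ with non-zero $V^j\in\mathcal{P}_n$. Moreover, for each $j$ there are $i$ and $T\in\mathcal{Q}_n$ such that $\LL_i$ induces an isomorphism $V^j\to W/T$, and
\begin{equation}\label{others}
\sum_{(i',j')\neq(i,j)}\LL_{i'}(V^{j'})=W.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The unions $\mathcal{P}=\bigcup\mathcal{P}_n$ and $\mathcal{Q}=\bigcup\mathcal{Q}_n$ are modular lattices of finite length. We first prove the lemma with these in place of $\mathcal{P}_n$ and $\mathcal{Q}_n$. The filtrations that we use are the weight filtrations of Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP}, but we prove what we need about them.

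Call an inclusion $U\subseteq U'$ in either lattice \emph{split} if the interval $[U,U']$ is a complemented lattice. We recall from \cite[Chapter IV]{Bi} that, just as for semisimple modules, this holds if and only if $U'$ is a join of atoms of the interval, and if and only if $U$ is a meet of its coatoms. It is inherited by subintervals. If $U\subseteq U'$ is split in $\mathcal{P}$ and $T\subseteq T'$ is split in $\mathcal{Q}$, then so are
\begin{equation}\label{split}
T+\LL_i(U)\subseteq T'+\LL_i(U')\quad\text{and}\quad U\cap\LL_i^{-1}(T)\subseteq U'\cap\LL_i^{-1}(T').
\end{equation}
Indeed, taking images or preimages under $\LL_i$, adding a fixed element, and intersecting with a fixed element all send an interval of length one to an interval of length at most one. So the first assertion follows from the criterion with atoms, and the second from the criterion with coatoms.

A \emph{filtration} of $\mathcal{P}$ will mean an increasing, right-continuous family $(V_\lambda)_{\lambda\in\RR}$ in $\mathcal{P}$, running from $0$ to $V$, such that $V_\lambda\subseteq V_{\lambda+1}$ is split for every $\lambda$. Its \emph{weights} $\lambda_1\leq\dots\leq\lambda_d$ are defined by $\dim V_\lambda=|\{j\ |\ \lambda_j\leq\lambda\}|$, and its \emph{cost} is $\sum_j\lambda_j^2$.

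There is a filtration of least cost. To see this, note that a filtration is given by a maximal chain $0=C_0\subset\dots\subset C_s=V$ in $\mathcal{P}$ and the points $\tau_1\leq\dots\leq\tau_s$ at which its steps are taken. The only constraints are that $\tau_q-\tau_p\geq1$ whenever $C_{p-1}\subset C_q$ is not split. These constraints are closed and satisfiable, and only finitely many minimisation problems arise as the chain varies. Since filtrations can be translated, the weights of a filtration of least cost sum to zero.

Choose filtrations $(V_\lambda)$ of $\mathcal{P}$ and $(W_\lambda)$ of $\mathcal{Q}$ of least cost. Fix $i$ and put
\[ V'_\lambda=V_\lambda\cap\LL_i^{-1}(W_\lambda),\qquad W'_\lambda=W_\lambda+\LL_i(V_\lambda). \]
These are filtrations by \eqref{split}, and $\dim V'_\lambda+\dim W'_\lambda=\dim V_\lambda+\dim W_\lambda$. The total cost is therefore unchanged, so both new filtrations have least cost. In particular, the weights of $(V'_\lambda)$ sum to zero. As $V'_\lambda\subseteq V_\lambda$, this forces $V'_\lambda=V_\lambda$.

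Hence $\LL(V_\lambda)\subseteq W_\lambda$, and so $\dim W_\lambda-\alpha\dim V_\lambda\geq0$. The integral of this function over $\RR$ is zero, because $\dim W=\alpha d$ and both sets of weights sum to zero. It therefore vanishes identically, and each non-zero $V_\lambda$ is critical. If (a) fails, both filtrations have a single jump, which means that $\mathcal{P}$ and $\mathcal{Q}$ are complemented.

In this case, write $V=V^1\oplus\dots\oplus V^\ell$ with each $V^j$ an atom of $\mathcal{P}$, and fix $j$. For each $i$, either $\LL_i(V^j)=0$, or $\LL_i$ maps $V^j$ isomorphically onto an atom of $\mathcal{Q}$. If \eqref{others} holds for some $i$ of the second kind, we take $T$ to be a complement of $\LL_i(V^j)$ in $\mathcal{Q}$. Otherwise each $\LL_i(V^j)$ meets the sum in \eqref{others} trivially, and so
\[ W=\LL_1(V^j)\oplus\dots\oplus\LL_k(V^j)\oplus\LL\Big(\sum_{j'\neq j}V^{j'}\Big). \]
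Comparing dimensions shows that $V^j$ is critical, and that $\alpha$ is the number of $i$ with $\LL_i(V^j)\neq0$. Every line in $V^j$ is then free and critical, a contradiction. This gives (b).

It remains to bound $n$. Fix $k$, $d$ and $\dim W\leq kd$. By quantifier elimination over $\CC$, the tuples of matrices that satisfy the hypotheses but not the conclusion for a given $n$ form a constructible set $\Omega_n$. We have shown that these decreasing sets have empty intersection. Their Zariski closures are eventually equal to one algebraic set, and from then on each $\Omega_n$ contains a dense open subset of it. By Baire's theorem this algebraic set is empty.
\end{proof}

We can now prove the central result of the paper.

\begin{Proposition}\label{ent}
Suppose that $\LL$ has no free critical line, and that $\Delta(X|Z)\leq\delta$. Then there are a critical subspace $U$ and a random variable $S$, on an extension of the probability space, such that $Z'=(Z,X/U,S)$ satisfies
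\[ H(X|Z')\geq\frac{\dim U}{d}H(X|Z)-O(\delta),\qquad\Delta(X|Z')\ll\delta,\qquad\sigma(X|Z')\ll\delta. \]
\end{Proposition}

\begin{proof}
We use induction on $d$. We may assume that $W=\LL(V)$. Put $\tau=H(X|Z)/d$ and $h(U)=H(X|Z,X/U)$.

\emph{Passing to a critical subspace.} Let $U$ be critical. The induced system $V/U\to W/\LL(U)$ multiplies the dimension of every subspace by at least $\alpha$. So Lemma \ref{hn} gives $H(Y/\LL(U)|\bZ)\geq\alpha H(X/U|Z)$. As $Y/\LL(U)$ is determined by the variables $X_i/U$, the chain rule yields
\begin{equation}\label{fibre}
\Delta(X|Z,X/U)\leq\delta.
\end{equation}
Suppose that some critical $U\neq V$ has $h(U)\geq\tau\dim U-O(\delta)$. After subtracting a function of $X/U$ from $X$, we can apply the induction hypothesis to the restriction of $\LL$ to $U$, with $(Z,X/U)$ in place of $Z$. This proves the proposition. In particular, we may assume that $h(U)<\tau\dim U$ for every critical $U\neq V$.

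\emph{A lower bound for all projections.} Let $U_t$ be as in Lemma \ref{hn}. If $t>\tau$ and $U_t\neq0$, then $h(U_t)>\tau\dim U_t$. So $U_t\neq V$, and $U_t$ is not critical. As $\alpha$ has denominator at most $d$, the integrand in \eqref{def} is at least $1/d$ for such $t$. Using $\int_0^\infty\dim U_t\,dt=\tau d$, we get
\[ \int_0^\tau(d-\dim U_t)\,dt=\int_\tau^\infty\dim U_t\,dt\leq d^2\delta. \]
Hence $U_t=V$ for $0<t<\tau_0$, where $\tau_0=\max(\tau-d^2\delta,0)$. If $V$ is not critical, then \eqref{def} gives $\tau_0\leq d\delta$, so $H(X|Z)\ll\delta$. By \eqref{fibre}, any critical $U$ and a constant $S$ will then do. We therefore assume that $V$ is critical, so that $\dim W=\alpha d$.

For a subspace $\Lambda\subseteq V^k$, define its \emph{excess} to be
\[ e(\Lambda)=H(\bX/\Lambda|\bZ)-\tau_0\operatorname{codim}\Lambda. \]
Lemma \ref{hn} shows that $e\geq0$. Since $e$ is submodular, both $e(\Lambda+\Lambda')$ and $e(\Lambda\cap\Lambda')$ are at most $e(\Lambda)+e(\Lambda')$.

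Let $p_i:V^k\to V$ be the coordinate maps, let $s=\sum_i\LL_ip_i$, and put $\Lambda_i=\bigcap_{i'\neq i}\ker p_{i'}$. We have $H(X|Z)=\tau_0d+O(\delta)$ and $H(Y|\bZ)=\tau_0\dim W+O(\delta)$. So $\ker p_i$, $\Lambda_i$ and $\ker s$ have excess $O(\delta)$. Preimages under the surjections $p_i$ and $s$ respect sums and intersections, and
\[ s^{-1}(\LL_i(U))=\ker s+(p_i^{-1}(U)\cap\Lambda_i),\qquad
p_i^{-1}(\LL_i^{-1}(T))=\ker p_i+(s^{-1}(T)\cap\Lambda_i). \]
Moreover, $e(p_i^{-1}(U))$ does not depend on $i$. With $n$ as in Lemma \ref{lat}, it follows by induction that
\begin{equation}\label{tight}
e(p_i^{-1}(U))\ll\delta\quad(U\in\mathcal{P}_n),\qquad e(s^{-1}(T))\ll\delta\quad(T\in\mathcal{Q}_n).
\end{equation}
In case (a) of that lemma, \eqref{tight} provides a critical $U\neq V$ with $h(U)\geq\tau\dim U-O(\delta)$, and we are done. So we assume (b).

\emph{Finding small doubling.} Let $X^j$ denote the component of $X$ in the $j$th summand of the decomposition in (b), and let $d_j$ be the dimension of this summand. Fix $j$, take $i$ and $T$ from (b), and put
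\[ P=\LL_i(X_i^j)/T,\qquad Q=Y/T,\qquad R=Q-P. \]
These are linear functions of $\bX$ with values in $W/T$. By \eqref{tight}, the kernels $\Lambda_P$ and $\Lambda_Q$ of the first two have excess $O(\delta)$. So does the kernel of the third, which is
\[ (\Lambda_P\cap\Lambda_Q)+(p_i^{-1}(V^j)\cap\Lambda_i). \]
By \eqref{others}, the linear map defining $(P,R)$ is onto $(W/T)^2$. Thus, given $\bZ$, each of $P,Q,R$ has entropy $\tau_0d_j+O(\delta)$, while
\[ H(P,Q|\bZ)=H(P,R|\bZ)\geq2\tau_0d_j. \]
Therefore $I(P;R|\bZ)\ll\delta$ and $I(P;Q|\bZ)\ll\delta$. Averaging Lemma \ref{bsg} over $\bZ$ gives $\sigma(P|Q,\bZ)\ll\delta$.

Now $P$ is an injective linear function of $X_i^j$, and $(X_i,Z_i)$ is independent of the $Z_{i'}$ with $i'\neq i$. Sample $S_j$ from $(X^j,Z)$ according to the conditional law of $(Q,(Z_{i'})_{i'\neq i})$ given $(X_i^j,Z_i)$. The estimates above become
\[ H(X^j|Z)=\tau_0d_j+O(\delta),\qquad I(X;S_j|Z)=I(X^j;S_j|Z)\ll\delta,\qquad\sigma(X^j|Z,S_j)\ll\delta. \]
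We sample $S_1,\dots,S_\ell$ independently given $(X,Z)$, and set $S=(S_1,\dots,S_\ell)$. Then
\[ I(X;S|Z)\leq\sum_jI(X;S_j|Z)\ll\delta. \]
This proves the first assertion with $U=V$. The second follows, since further conditioning does not increase the entropy of $Y$. Finally, \eqref{cond} gives $\sigma(X^j|Z,S)\ll\delta$. By subadditivity of entropy,
\[ \sigma(X|Z,S)\leq\sum_j\big(\sigma(X^j|Z,S)+H(X^j|Z,S)\big)-H(X|Z,S)\ll\delta.\qedhere \]
\end{proof}

For a rational subspace $G\subseteq V$, we write
\[ \Delta(G)=\dim_{\QQ}\LL(G)-\alpha\dim_{\QQ}G. \]
Let $A$ be the set of combinations of a basis of $G$ with coefficients in $\{1,\dots,M\}$. Applying \eqref{power} and letting $M\to\infty$, we see that $\Delta(G)\geq0$. The next lemma allows different subspaces in the different summands. Its argument with cyclic shifts appears in \cite[Lemma 2.1]{Ya}.

\begin{lemma}\label{cyc}
For rational subspaces $G_1,\dots,G_k$ of $V$, with indices read modulo $k$,
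\[ \Delta(G_1+\dots+G_k)\leq\sum_{j=1}^k\dim_{\QQ}\Big(\sum_{i=1}^k\LL_i(G_{i+j})\Big)-\alpha\sum_{i=1}^k\dim_{\QQ}G_i. \]
\end{lemma}

\begin{proof}
Regard the right side as a function $D$ on $k$-tuples of subspaces of a fixed rational subspace containing all the $G_i$. It is submodular and invariant under cyclic shifts, and $D(G,\dots,G)=k\Delta(G)$. Its minimisers are closed under sums, so the largest minimiser is invariant under shifts. Hence $D\geq0$, and submodularity now shows that $D$ is subadditive. Adding the $k$ shifts of $(G_1,\dots,G_k)$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{str}]
Put $N=|A|$ and $\delta=\log K$, so that $\delta\gg1$. If $\CC v$ is a free critical line, then $G=\QQ v$ has $\Delta(G)=0$, and we are done. If $\log N\ll\delta$, then any rational line in a critical subspace will do. So we assume that there is no free critical line and that $\log N$ exceeds a large multiple of $\delta$.

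Apply Proposition \ref{ent} with $X$ uniform on $A$ and $Z$ constant. For each value $z'$ of $Z'$, apply Lemma \ref{epfr} to $X_{z'}$ to obtain $\Gamma_{z'}$, and put $Z''=(Z',X/\Gamma_{Z'})$. This further conditioning lowers the entropy of $X$ by $O(\delta)$. Consequently
\begin{equation}\label{zz}
H(X|Z'')\geq\frac{\log N}{2d}\quad\text{and}\quad\Delta(X|Z'')\ll\delta.
\end{equation}
Given $Z''=z$, the variable $X$ lies in a coset of the rational subspace $G(z)=\Gamma_{z'}\cap U$, and the mean of $\dim_{\QQ}G(z)$ is $O(\delta)$. Translate $X_z$ into $G(z)$, and let $G_t(z)\subseteq G(z)$ be the subspaces attached to it by Lemma \ref{hn} over $\QQ$.

Let $z_1,\dots,z_k$ be independent samples of $Z''$, and put $G_t=\sum_iG_t(z_i)$. Every cyclic shift of $(z_1,\dots,z_k)$ has the same law. So Lemmas \ref{cyc} and \ref{hn} give
\[ \mathbb{E}\int_0^\infty\Delta(G_t)\,dt\leq k\Delta(X|Z'')\ll\delta. \]
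As $H(X_z)\leq\log N$ for all $z$, \eqref{zz} shows that $H(X_{z_1})\geq(\log N)/(4d)$ with probability at least $1/(4d)$. By Markov's inequality, we can therefore fix $z_1,\dots,z_k$ so that
\[ \int_0^\infty\dim_{\QQ}G_t\,dt\geq\frac{\log N}{4d},\qquad
\int_0^\infty\Delta(G_t)\,dt\ll\delta,\qquad\sum_i\dim_{\QQ}G(z_i)\ll\delta. \]
For some $t$ we then have $G_t\neq0$ and $\Delta(G_t)\ll(\delta/\log N)\dim_{\QQ}G_t$. We take $G=G_t$.
\end{proof}

\section{Proof of Theorem \ref{main}}

In this section, implied constants may depend on the maps under consideration. The inequality $\mu(N)\geq N^{\alpha}$ is \eqref{power}.

We next prove the upper bounds, by extending the construction of \cite{KL}. Choose a critical subspace defined over a finitely generated field $F$ of transcendence degree $r$. Then $F$ is a finite extension of some $F_0=\QQ(t_1,\dots,t_r)$. After choosing a basis of $F$ over $F_0$, we may regard the restricted maps as maps $F_0^p\to F_0^q$, where $q=\alpha p$. Multiplying them all by a common denominator does not affect cardinalities. So we may assume that their entries lie in $\mathbb{Z}[t_1,\dots,t_r]$, and have degree at most $h$ in each variable.

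Let $B(D,M)$ be the set of integer polynomials with degree less than $D$ in each variable and coefficients in $[-M,M]$. For $A=B(D,M)^p$ we have
\[ |A|=(2M+1)^{pD^r}\quad\text{and}\quad\LL(A)\subseteq B(D+h,O(M))^q. \]
Given $N\geq2$, take $D=\lceil(\log N)^{1/(r+1)}\rceil$, and let $M$ be the least positive integer with $|A|\geq N$. Passing to a subset of size $N$, we find that
\[ \log\mu(N)\leq q(D+h)^r\Big(\frac{\log N}{pD^r}+O(1)\Big)=\alpha\log N+O\big((\log N)^{r/(r+1)}\big). \]
This proves the upper bound both for $r=0$ and for $r\geq1$.

For the remaining lower bound we need an isoperimetric inequality. Inequalities of this kind for an algebra acting on itself are studied in \cite{DA}; we require one for modules.

\begin{lemma}\label{iso}
Let $g_1,\dots,g_m$ be endomorphisms of a finite-dimensional complex vector space $E$, and let $r\geq1$. Suppose that, for every non-zero invariant subspace and every basis of it, the entries of the restricted maps generate a field of transcendence degree at least $r$. Then every non-zero rational subspace $\Gamma\subseteq E$ satisfies
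\[ \partial\Gamma:=\sum_{l=1}^m\dim_{\QQ}\big((\Gamma+g_l\Gamma)/\Gamma\big)\gg(\dim_{\QQ}\Gamma)^{1-1/r}. \]
\end{lemma}

\begin{proof}
We use induction on $\dim E$. Let $\mathcal{R}$ be the $\QQ$-algebra generated by $1,g_1,\dots,g_m$. The quantity $\dim_{\QQ}((\Gamma+x\Gamma)/\Gamma)$ is subadditive under both sums and products of operators $x$. It is therefore $O_x(\partial\Gamma)$ for each $x\in\mathcal{R}$. Also, $\partial(\Gamma\cap E')\leq\partial\Gamma$ for every invariant subspace $E'$.

Suppose that there are proper invariant subspaces $E_1,E_2$, and elements $x_1,\dots,x_u$ of $\mathcal{R}$ whose common kernel is $E_1$ and whose images lie in $E_2$. Then
\begin{align*}
\dim_{\QQ}\Gamma&\leq\dim_{\QQ}(\Gamma\cap E_1)+\sum_l\dim_{\QQ}x_l\Gamma\\
&\leq\dim_{\QQ}(\Gamma\cap E_1)+u\dim_{\QQ}(\Gamma\cap E_2)+O(\partial\Gamma).
\end{align*}
One of the last three terms is $\gg\dim_{\QQ}\Gamma$, and the result follows directly or by induction.

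This applies if $\mathcal{R}$ has non-zero ideals with $J_2J_1=0$. We let $E_i$ be the common kernel of $J_i$, and choose $x_1,\dots,x_u\in J_1$ with the same complex span as $J_1$. It also applies if some non-zero central element $z$ of $\mathcal{R}$ is singular, with $E_1=\ker z$ and $E_2=zE$. So we may assume that $\mathcal{R}$ is prime, and that the field of fractions $F$ of its centre acts on $E$.

We claim that $F$ has transcendence degree at least $r$. Let $E'$ be a minimal non-zero invariant subspace. By Schur's lemma, $F$ acts on $E'$ by scalars, through an embedding into $\CC$. Let $F'\subseteq\CC$ be the algebraic closure of its image. By Lemma \ref{posner}, the $F'$-span of $\mathcal{R}$ in $\operatorname{End}(E')$ is a finite-dimensional $F'$-algebra. Hence $E'$ contains a simple module $M$ for this algebra, of finite dimension over $F'$. By Burnside's theorem, $\mathcal{R}$ spans $\operatorname{End}_{F'}(M)$, so $M\otimes_{F'}\CC$ is simple. The natural map $M\otimes_{F'}\CC\to E'$ is therefore an isomorphism. In a basis of $M$, the restrictions of the $g_l$ to $E'$ have entries in $F'$, and the claim follows.

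Choose algebraically independent central elements $z_1,\dots,z_r\in\mathcal{R}$. As $E$ is a vector space over $\QQ(z_1,\dots,z_r)$, the space $\Gamma$ lies in a free module $\QQ[z_1,\dots,z_r]^w$. Fix a monomial order on this module. The leading monomials of the non-zero elements of $\Gamma$ form sets $\Sigma_1,\dots,\Sigma_w\subseteq\mathbb{Z}^r$, one for each coordinate, of total size $\dim_{\QQ}\Gamma$. The leading monomials of $\Gamma+z_j\Gamma$ include each $\Sigma_l$ and its translate by $e_j$. Hence
\[ \sum_{l=1}^w\nu_{e_j}(\Sigma_l)\leq\dim_{\QQ}\big((\Gamma+z_j\Gamma)/\Gamma\big)\ll\partial\Gamma. \]
For non-empty $\Sigma_l$, the Loomis--Whitney inequality gives $|\Sigma_l|^{1-1/r}\leq\sum_j\nu_{e_j}(\Sigma_l)$. We sum over these $l$ and use the subadditivity of $x\mapsto x^{1-1/r}$.
\end{proof}

\begin{Proposition}\label{defect}
Let $\LL$ be a system with $r\geq1$. Then every non-zero rational subspace $G$ of a critical subspace satisfies $\Delta(G)\gg(\dim_{\QQ}G)^{1-1/r}$.
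\end{Proposition}

\begin{proof}
The function $U\mapsto\dim\LL(U)-\alpha\dim U$ is non-negative and submodular, so there is a largest critical subspace. Restricting to it, we may assume that $V$ is critical and $W=\LL(V)$. As $r\geq1$, we have $W\neq0$. Let $\Phi:V^a\to W^b$ be the isomorphism from Lemma \ref{king}, and let $\Psi_{uv}:W\to V$ be the blocks of its inverse. On $E=V\oplus W$, consider the projection onto $V$ together with the maps $\LL_i$ and $\Psi_{uv}$, extended by zero.

These operators satisfy the hypothesis of Lemma \ref{iso}. Indeed, a non-zero invariant subspace has the form $V'\oplus W'$, and $\Phi$ maps $(V')^a$ bijectively onto $(W')^b$. So $V'$ is critical and $W'=\LL(V')$. Suppose that in some basis of $V'\oplus W'$ our operators have entries in a field $F$. As the projection is one of them, the $F$-span of this basis contains bases of $V'$ and $W'$. Thus $V'$ is defined over $F$, and $F$ has transcendence degree at least $r$.

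Now take $\Gamma=G\oplus\LL(G)$, which is invariant under the projection and the $\LL_i$. Since the matrices $B_i$ are rational, $\Phi(G^a)\subseteq\LL(G)^b$, and the codimension is $b\Delta(G)$. So $G^a$ has codimension $b\Delta(G)$ in $\Phi^{-1}(\LL(G)^b)$. Projecting to the $u$th coordinate, we see that $G$ has codimension at most $b\Delta(G)$ in $G+\Psi_{uv}(\LL(G))$. Hence $\partial\Gamma\ll\Delta(G)$, and Lemma \ref{iso} completes the proof.
\end{proof}

To finish the proof of Theorem \ref{main}, let $r\geq1$ and $K=\max(2,\mu(N)/N^{\alpha})$. Apply Theorem \ref{str} to a set attaining $\mu(N)$, and let $D=\dim_{\QQ}G$. Then $D\ll\log K$, and Proposition \ref{defect} gives
\[ D^{1-1/r}\ll\Delta(G)\ll\frac{D\log K}{\log N}. \]
It follows that $\log N\ll D^{1/r}\log K\ll(\log K)^{1+1/r}$. For large $N$, this is the required lower bound. \qed

\section{Proof of Theorem \ref{inv}}

Here implied constants again depend only on $k$ and $d$. Put $N=|A|$ and $\delta=\log K$, and let $X$ be uniform on $A$. Since $\LL$ is stable and $d\geq2$, there is no critical line. So Proposition \ref{ent} applies with $Z$ constant, and we must have $U=V$. Thus there is a random variable $S$ with
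\[ \big(\log N-H(X|S)\big)+\sigma(X|S)\ll\delta. \]
Conditioning on a suitable value of $S$, we obtain a random variable $X'$, supported on $A$, with $H(X')=\log N+O(\delta)$ and $\sigma(X')\ll\delta$.

Apply Lemma \ref{toset} to $X'$, and take $X_B$ independent of $X'$. Then $\rho(X',X_B)\ll\delta$, so both $\log|B|$ and $H(X'-X_B)$ equal $\log N+O(\delta)$. Therefore
\[ H(X'|X'-X_B)=H(X')+\log|B|-H(X'-X_B)\geq\log N-O(\delta). \]
Given $X'-X_B=x$, the variable $X'$ lies in $A\cap(x+B)$. So for some $x$, the set $A'=A\cap(x+B)$ has at least $K^{-O(1)}N$ elements. Moreover,
\[ |A'+A'|\leq|B+B|\leq K^{O(1)}N\leq K^{O(1)}|A'|, \]
which proves Theorem \ref{inv}. \qed

\begin{proof}[Proof of Corollary \ref{lines}]
Let $V=\CC^d$ and $W=\bigoplus_iV/\CC v_i$, and let $\LL_i$ be the quotient map onto the $i$th summand. These maps are given by real matrices, and $|\LL(A)|=\nu(A)^k$ for $A\subseteq\RR^d$. A non-zero proper subspace $U$ contains at most $\dim U$ of the $v_i$, so
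\[ \frac{\dim\LL(U)}{\dim U}\geq k-1>k-\frac kd=\frac{\dim\LL(V)}{\dim V}. \]
Thus $\LL$ is stable, with $\alpha=k(1-1/d)$. Clearly $V$ is defined over the field generated by the coordinates of the $v_i$. Conversely, if $V$ is defined over $F$, then the kernels $\CC v_i$ are $F$-rational in some basis. Their projective coordinates with respect to the frame $\CC v_1,\dots,\CC v_{d+1}$ then lie in $F$. Hence the two meanings of $r$ agree, and we may apply Theorems \ref{main} and \ref{inv}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bi} G. Birkhoff, \emph{Lattice theory}, 3rd ed., Amer. Math. Soc., 1967.

\bibitem{BS} E. Breuillard and N. de Saxc\'e, \emph{A subspace theorem for manifolds}, arXiv:2101.04055.

\bibitem{Bu} B. Bukh, \emph{Sums of dilates}, Combin. Probab. Comput. \textbf{17} (2008), 627--639.

\bibitem{CDKSY} M. Christ, J. Demmel, N. Knight, T. Scanlon and K. Yelick, \emph{Communication lower bounds and optimal algorithms for programs that reference arrays, Part 1}, arXiv:1308.0068.

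\bibitem{CLt} D. Conlon and J. Lim, \emph{Sums of transcendental dilates}, arXiv:2212.10128.

\bibitem{CLl} D. Conlon and J. Lim, \emph{Sums of linear transformations}, Trans. Amer. Math. Soc. \textbf{378} (2025), 7009--7032.

\bibitem{CLa} D. Conlon and J. Lim, \emph{Sums of algebraic dilates}, arXiv:2508.18586.

\bibitem{DA} M. D'Adderio, \emph{On isoperimetric profiles of algebras}, arXiv:0808.2219.

\bibitem{DW} H. Derksen and J. Weyman, \emph{Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. \textbf{13} (2000), 467--479.

\bibitem{DZ} M. Domokos and A. N. Zubkov, \emph{Semi-invariants of quivers as determinants}, Transform. Groups \textbf{6} (2001), 9--24.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. (2) \textbf{201} (2025), 515--549.

\bibitem{GMT} B. Green, F. Manners and T. Tao, \emph{Sumsets and entropy revisited}, arXiv:2306.13403.

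\bibitem{HKKP} F. Haiden, L. Katzarkov, M. Kontsevich and P. Pandit, \emph{Semistability, modular lattices, and iterated logarithms}, arXiv:1706.01073.

\bibitem{Ki} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.

\bibitem{KL} S. Konyagin and I. \L aba, \emph{Distance sets of well-distributed planar sets for polygonal norms}, Israel J. Math. \textbf{152} (2006), 157--179.

\bibitem{KP} D. Krachun and F. Petrov, \emph{Tight lower bound on $|A+\lambda A|$ for algebraic integer $\lambda$}, arXiv:2311.09399.

\bibitem{LN} C. W. Lau and C. Nair, \emph{An entropic inequality in finite Abelian groups analogous to the unified Brascamp--Lieb inequality and the entropy power inequality}, Proc. IEEE Int. Symp. Inform. Theory, 2024.

\bibitem{LJM} A. Lopez Bruch, Y. Jing and A. Mudgal, \emph{Brunn--Minkowski type estimates for certain discrete sumsets}, arXiv:2409.05638.

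\bibitem{MR} J. C. McConnell and J. C. Robson, \emph{Noncommutative Noetherian rings}, revised ed., Amer. Math. Soc., 2001.

\bibitem{Mu} A. Mudgal, \emph{Sums of linear transformations in higher dimensions}, Q. J. Math. \textbf{70} (2019), 965--984.

\bibitem{Sa} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

\bibitem{Sc} T. Schoen, \emph{Near optimal bounds in Freiman's theorem}, Duke Math. J. \textbf{158} (2011), 1--12.

\bibitem{Ta} T. Tao, \emph{Sumset and inverse sumset theorems for Shannon entropy}, arXiv:0906.4387.

\bibitem{Ya} X.-H. Yan, \emph{Sums of several linear transformations}, arXiv:2612.05519.

\end{thebibliography}

\end{document}
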